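\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{{\cal S}^{n\times n}}
\newcommand{\ow}{\overline w}
\newcommand{\uw}{\underline w}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\done}{\hfill$\Box$\medskip}
\begin{document}
\title{Asymptotics at isolated singularities for general conformally invariant fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Isolated singularities of conformally invariant elliptic equations have been studied by many authors; see \cite{CGS}, \cite{KMPS}, \cite{Li}, \cite{HLT}, \cite{HLL} and the works cited there. The finest results concern equations with a divergence structure. In this paper we determine the behavior near an isolated singularity without using any such structure.

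For $n\ge3$, let $u$ be a positive solution of
$$
-\Delta u=n(n-2)u^{\frac{n+2}{n-2}}\qquad\mbox{in } B_2\setminus\{0\}.
$$
Caffarelli, Gidas and Spruck \cite{CGS} proved three statements: $|x|^{\frac{n-2}2}u$ is bounded near the origin, $u$ is asymptotically radially symmetric, and $u$ is asymptotic to a single radial solution. Korevaar, Mazzeo, Pacard and Schoen \cite{KMPS} found the next term of the expansion.

Y.Y. Li \cite{Li} extended the first two statements to superharmonic solutions of general conformally invariant fully nonlinear equations. The third was extended to the $\sigma_k$ equations by Han, Li and Teixeira \cite{HLT}, with further terms of the expansion in \cite{HLT} and \cite{HLL}. Their arguments use the explicit radial solutions of \cite{CHY}, together with integral identities and second derivative estimates which are not available for general operators. To our knowledge the third statement has remained open in the general case. We prove it here with the optimal rate, assuming neither concavity nor homogeneity. We also replace superharmonicity by a condition which is necessary and sufficient.

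Let $\Sy$ be the space of real symmetric $n\times n$ matrices and $\Sy_+$ the cone of positive definite ones. Let $U\subset\Sy$ be open, let $F\in C^1(U)\cap C^0(\overline U)$, and put $V=\{M\in U\mid F(M)\ge1\}$. We use the following properties of $(F,U)$:
\begin{gather}
O^{-1}UO=U\ \ \forall\, O\in O(n),\qquad U+\Sy_+\subset U,\label{h1}\\
F(O^{-1}MO)=F(M),\quad \Big(\frac{\partial F}{\partial M_{ij}}(M)\Big)>0\qquad\forall\, M\in U,\ O\in O(n),\label{h2}\\
F<1\ \mbox{on }\partial U,\qquad cI\in U\ \mbox{and}\ F(cI)=1\ \mbox{for some } c>0,\label{h3}\\
V\ \mbox{contains no line of the form}\ \{\diag(a,q,\dots,q)\mid a\in\R\}.\label{h4}
\end{gather}
With
$$
A^u=-\frac2{n-2}u^{-\frac{n+2}{n-2}}\nabla^2u+\frac{2n}{(n-2)^2}u^{-\frac{2n}{n-2}}\nabla u\otimes\nabla u-\frac2{(n-2)^2}u^{-\frac{2n}{n-2}}|\nabla u|^2I,
$$
a {\it solution} is a positive $C^2$ function satisfying
\begin{equation}
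F(A^u)=1,\qquad A^u\in U.\label{eq}
\end{equation}
Our last condition is that
\begin{equation}
\mbox{(\ref{eq}) has no solution on $\R^n$ which depends only on $x_1$.}\label{h5}
\end{equation}
Lemma \ref{crit} expresses (\ref{h5}) as an integral test on $F$.

The standard examples are $F(M)=f(\lambda(M))$ on $U=\{\lambda(M)\in\Gamma\}$, where $\lambda(M)$ denotes the eigenvalues. Here $\Gamma$ is an open convex symmetric cone with $\{\lambda_i>0\ \forall i\}\subset\Gamma\subset\{\sum\lambda_i>0\}$. The function $f\in C^1(\Gamma)\cap C^0(\overline\Gamma)$ is symmetric and homogeneous of degree one, has positive partial derivatives, and vanishes on $\partial\Gamma$. All these pairs, among them $\sigma_k^{1/k}$ and $(\sigma_k/\sigma_l)^{1/(k-l)}$, satisfy (\ref{h1})--(\ref{h4}) and (\ref{h5}). More generally, (\ref{h5}) holds whenever $U$ is a cone and
\begin{equation}
\diag(1,-1,\dots,-1)\notin\overline U.\label{cll}
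\end{equation}

Throughout, $n\ge3$, $B_r(x)$ is the open ball with center $x$ and radius $r$, and $B_r=B_r(0)$. Constants may depend on $(F,U)$ and on the solution.

\begin{thm}\label{main}
Let $(F,U)$ satisfy (\ref{h1})--(\ref{h4}) and (\ref{h5}), and let $u$ be a solution in $B_2\setminus\{0\}$. Then there is a radial solution $u^*$ in $\R^n\setminus\{0\}$ such that
\begin{equation}
u(x)=u^*(x)\big(1+O(|x|)\big)\qquad\mbox{as } x\to0.\label{asym}
\end{equation}
\end{thm}

\begin{rem}
For no $(F,U)$ can $O(|x|)$ be replaced by $o(|x|)$. Condition (\ref{h5}) is necessary, and (\ref{h4}) cannot be omitted. See Section 5.
\end{rem}

The bound in \cite[Theorem 1.1]{Li} now holds with a sharp constant which is independent of the solution.

\begin{cor}\label{cor}
Under the hypotheses of Theorem \ref{main},
\begin{equation}
\limsup_{x\to0}|x|^{\frac{n-2}2}u(x)<(2c)^{-\frac{n-2}4}.\label{sharp}
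\end{equation}
Suppose also that $U$ is a cone, that $F$ is homogeneous of degree one, and that $D=\diag(-1,1,\dots,1)\in U$ with $F(D)>0$. Then the constant in (\ref{sharp}) is optimal. Moreover, either $u(x)=a+O(|x|)$ for some $a>0$, or $|x|^{\frac{n-2}2}u^*(x)$ is a positive periodic function of $\log|x|$.
\end{cor}

The next theorem says exactly when the upper bound is valid.

\begin{thm}\label{iff}
Let $(F,U)$ satisfy (\ref{h1})--(\ref{h3}). The following are equivalent.
\begin{enumerate}
\item[(i)] Condition (\ref{h5}) holds.
\item[(ii)] Every solution in $B_2\setminus\{0\}$ satisfies $\limsup_{x\to0}|x|^{\frac{n-2}2}u(x)<\infty$.
\item[(iii)] Every solution in $\R^n$ has the form $\big(a/(d+|x-\bar x|^2)\big)^{\frac{n-2}2}$ with $a,d>0$.
\end{enumerate}
If they hold, every solution in $B_2\setminus\{0\}$ satisfies, near the origin,
\begin{equation}
|\nabla\log u(x)|\le\frac C{|x|},\qquad |e\cdot\nabla\log u(x)|\le C\quad\mbox{for } |e|=1,\ e\perp x.\label{grad}
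\end{equation}
\end{thm}

\begin{rem}
For superharmonic solutions, (ii) is due to Li \cite{Li} and (iii) to A. Li and Y.Y. Li \cite{LL}. Chu, Li and Li \cite{CLL} proved (iii) for cones satisfying (\ref{cll}), allowing Lipschitz $F$. They showed that (\ref{cll}) is optimal as a condition on the cone, and they announced extensions to other sets. Theorem \ref{iff} decides the question for each individual $F$.
\end{rem}

For complete singularities we also obtain the analogue of the expansion in \cite{KMPS}.

\begin{thm}\label{ref}
In addition to the hypotheses of Theorem \ref{main}, assume that $F\in C^{1,\alpha}_{loc}(U)$ for some $\alpha\in(0,1)$ and that $\liminf_{x\to0}|x|^{\frac{n-2}2}u(x)>0$. Then, for some $b\in\R^n$ and $\gamma>0$,
$$
u=u^*+\big((n-2)u^*+x\cdot\nabla u^*\big)\,b\cdot x+O\big(|x|^{1+\gamma}u^*\big)\qquad\mbox{as } x\to0.
$$
\end{thm}

\begin{rem}\label{super}
For a solution with $\Delta u\le0$, as in \cite{Li}, Theorems \ref{main} and \ref{ref} hold without (\ref{h5}). On the other hand, the upper bound in \cite{Li} also covers pairs for which $\{F=1\}$ is not closed, and we do not treat these. We do not know whether, without (\ref{h4}), (\ref{asym}) still holds with $u^*$ defined only near the origin.
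\end{rem}

The main difficulty in Theorem \ref{main} is to exclude an infinite tower of bubbles joined by ever thinner necks. This is normally done with the Pohozaev identity. We use instead Alexandrov reflection in spheres centered at the singularity, in the spirit of \cite{GNN} and \cite{KKS}, and we start the reflection with Savin's small perturbation theorem \cite{S}. In the remaining cases we work with the maximum and minimum of $u$ over spheres. These satisfy opposite ordinary differential inequalities, a device also used in \cite{LN}, and we find an exact radial solution between them or close to both.

Section 2 contains the proof of Theorem \ref{iff}, and Section 3 that of Theorem \ref{main}. Corollary \ref{cor} and Theorem \ref{ref} are proved in Section 4. Section 5 is about sharpness.

\section{Proof of Theorem \ref{iff}}

We begin with a reduction. By (\ref{h1})--(\ref{h3}), $V$ is closed, $0\notin V$, and $F>1$ on $V+\Sy_+$. Hence for each $M\in\Sy$ there is exactly one number $s(M)$ with $M-s(M)I\in U$ and $F(M-s(M)I)=1$. By the implicit function theorem, $s$ is as smooth as $F$ and its gradient is positive definite. Replacing $F$ by $1+s$ changes neither $V$ nor the solutions. So we may assume that $U=\Sy$.

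The difference of two solutions then satisfies a linear elliptic equation with continuous coefficients. Thus the strong maximum principle and the Hopf lemma apply to any two ordered solutions. Recall also that a M\"obius transformation $\varphi$ acts on solutions by $u\mapsto|J_\varphi|^{\frac{n-2}{2n}}u\circ\varphi$.

For a solution $u$ in a punctured ball, put
$$
t=-\log|x|,\qquad\theta=\frac x{|x|},\qquad e^{-\frac{n-2}2w(t,\theta)}=|x|^{\frac{n-2}2}u(x),
$$
$$
\ow(t)=\max_\theta w(t,\theta),\qquad\uw(t)=\min_\theta w(t,\theta).
$$
With respect to $g=dt^2+d\theta^2$, the tensor
$$
A[w]=e^{2w}\Big(\nabla^2w+dw\otimes dw+\tfrac12(1-|\nabla w|^2)g-dt\otimes dt\Big)
$$
has the same eigenvalues as $A^u$. For a function $h(t)$, the eigenvalues of $A[h]$ are $(\mu,q,\dots,q)$, where
$$
q=q(h,h'),\qquad q(s,p):=\tfrac12e^{2s}(1-p^2),\qquad\mu=e^{2h}h''-q.
$$
Differentiation gives $q'=h'(q-\mu)$. Define
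$$
\phi(q)=\inf\{a\mid\diag(a,q,\dots,q)\in V\}\in[-\infty,\infty],\qquad\chi(q)=q-\phi(q).
$$
The function $\phi$ is nonincreasing and $\phi(c)=c$. The set where it is finite is an open interval, on which $\phi\in C^1$ and $\phi'<0$. Condition (\ref{h4}) says that $\phi>-\infty$. The radial equation is $\mu=\phi(q)$, that is,
\begin{equation}
h''=\Phi(h,h'),\qquad\Phi(s,p):=e^{-2s}\big(q+\phi(q)\big),\quad q=q(s,p).\label{ode}
\end{equation}

Call $h$ a {\it subsolution} if it is locally semiconvex and $h''\ge\Phi(h,h')$ a.e. Call it a {\it supersolution} if it is locally semiconcave and $h''\le\Phi(h,h')$ a.e. For such functions $h'$ means the right derivative. The derivative of a subsolution can only jump upward. On an interval where $h'>0$, the function $q$ is locally the sum of a Lipschitz function and a nonincreasing one, and
\begin{equation}
q'\le h'\chi(q)\quad\mbox{a.e.}\label{qin}
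\end{equation}
This inequality can therefore be integrated in the usual way. For supersolutions all these statements hold with the directions reversed.

\begin{lem}\label{subsup}
$\ow$ is a subsolution and $\uw$ is a supersolution.
\end{lem}

\pf{Proof} The function $\ow$ is a maximum of functions with locally bounded second derivatives, so it is locally semiconvex. Let $t_0$ be a point where it is twice differentiable. Its Taylor polynomial plus $\epsilon(t-t_0)^2$ is a function $h$ which touches $w$ from above at some $(t_0,\theta)$. There $F(A[h])\ge F(A[w])=1$. Now let $\epsilon\to0$. The proof for $\uw$ is the same. \done

\begin{lem}\label{blow}
Assume (\ref{h5}). If $h$ is a subsolution on $[t_0,\infty)$ and $h'(t_0)>0$, then $q(t_0)\ge c$.
\end{lem}

\pf{Proof} Suppose that $q(t_0)<c$. For $q\le c$ we have $\chi(q)\le q-c$. So, as long as $h'>0$, $q$ decreases, and
$$
h'^2=1-2qe^{-2h}\ge\min\{1,h'(t_0)^2\}.
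$$
Since $h'$ has no downward jumps, this persists for all $t\ge t_0$. Hence $h\to\infty$ and $q\to-\infty$. As $\phi(q(t))<\infty$ a.e., $\phi$ is finite on $(-\infty,c]$.

Let $Q$ be the maximal solution of
\begin{equation}
Q'=\chi(Q),\qquad Q(0)=0.\label{Q}
\end{equation}
Choose $t_1$ with $q(t_1)\le0$ and put $s_1=h(t_1)$. By (\ref{qin}), $q\le Q(h-s_1)$ for $t\ge t_1$. Thus $Q$ exists on $[0,\infty)$, and $h'\ge e^{-h}|2Q(h-s_1)|^{1/2}$. Since $h$ is finite for all $t$,
\begin{equation}
\int_1^\infty e^s|Q(s)|^{-1/2}ds=\infty.\label{KO}
\end{equation}

For $u=e^{-\frac{n-2}2\omega(x_1)}$ the eigenvalues of $A^u$ are $(\mu,q,\dots,q)$, where now
$$
\mu=e^{2\omega}\big(\omega''+\tfrac12\omega'^2\big),\qquad q=-\tfrac12e^{2\omega}\omega'^2.
$$
Again $q'=\omega'(q-\mu)$. The solution of $\mu=\phi(q)$ with $\omega(0)=\omega'(0)=0$ is even, has $\omega''(0)>0$, and satisfies $q=Q(\omega)$. Therefore
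\begin{equation}
|x_1|=\int_0^{\omega}e^s|2Q(s)|^{-1/2}ds.\label{oneD}
\end{equation}
By (\ref{KO}) it exists on all of $\R$, contrary to (\ref{h5}). \done

\begin{rem}
In the proofs of (ii), (\ref{grad}) and Theorems \ref{main} and \ref{ref}, condition (\ref{h5}) is used only through Lemma \ref{blow}. The lemma is applied only to functions obtained from $u$ by M\"obius transformations and limits. If $\Delta u\le0$, that is $\operatorname{tr}A^u\ge0$, all of them satisfy $\mu\ge-(n-1)q$. Then $q'\le nh'q$ in the proof above. So eventually $h'\ge\delta e^{\frac{n-2}2h}$ with $\delta>0$, which is impossible on a half line. This justifies Remark \ref{super}.
\end{rem}

For the rest of the section assume (\ref{h5}). Lemmas \ref{subsup} and \ref{blow} give $\ow'\le1$. In terms of $u$, every solution in $\overline B_r\setminus\{0\}$ satisfies
\begin{equation}
u\ge\min_{\partial B_r}u\qquad\mbox{in } B_r\setminus\{0\}.\label{mp}
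\end{equation}

The next lemma is a version of \cite[Theorem 1.6]{Li} without superharmonicity. Its proof is related to the study of conical singularities in \cite{CLN} and \cite{CLL}.

\begin{lem}\label{touch}
Let $u$ be a solution in $B_r\setminus\{0\}$ and $v$ a solution in $B_r$, with $u>v$ in $B_r\setminus\{0\}$. Then $\liminf_{x\to0}u(x)>v(0)$.
\end{lem}

\pf{Proof} Apply to both functions the M\"obius transformation
$$
x\mapsto\frac{x+|x|^2b}{1+2b\cdot x+|b|^2|x|^2}
$$
with a suitable $b$, and decrease $r$. We may then assume that $\nabla v(0)=0$. Let $\rho=r/4$. For a unit vector $e$ put
$$
\eta=e^{-K|x-\rho e|^2}-e^{-K\rho^2}\qquad\mbox{on } \Omega=\{\rho/2\le|x-\rho e|\le\rho\}.
$$
Let $L=-a^{ij}\partial_{ij}+\cdots$ be the linearization of $F(A^{\,\cdot})$ at $v$. Fix $K$, independent of $e$, so large that $L\eta+|L1|\eta<0$ on $\Omega$.

We claim that $u\ge v+\epsilon\eta$ in $\Omega\setminus\{0\}$ for some $\epsilon>0$ independent of $e$. For small $\epsilon$ this holds on the inner sphere, and $\eta=0$ on the outer sphere, which contains $0$. If the claim fails, $u-v-\epsilon\eta$ therefore has an interior minimum $-\delta$, with $0<\delta<\epsilon\eta$ at the minimum point. At that point
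$$
1=F(A^u)\le F(A^{v+\epsilon\eta-\delta})\le1+\epsilon(L\eta+|L1|\eta)+o(\epsilon).
$$
This is false for small $\epsilon$, and the claim follows.

Taking $x=|x|e$, we get $u(x)\ge v(0)+\delta_0|x|$ for all small $|x|$, with $\delta_0>0$. Now apply (\ref{mp}) on a small ball. \done

The rest of the section follows the moving sphere scheme of \cite{LZ}, \cite{LL} and \cite{Li}. Write
$$
u_{x,\lambda}(y)=\Big(\frac\lambda{|y-x|}\Big)^{n-2}u\Big(x+\frac{\lambda^2(y-x)}{|y-x|^2}\Big).
$$

\begin{lem}\label{ms}
Let $u$ be a solution in $B_2\setminus\{0\}$ and let $0<R<|x|\le\frac14$. If $u_{x,\lambda}<u$ on $\partial B_1$ for all $0<\lambda\le R$, then
\begin{equation}
e\cdot\nabla\log u(x+\lambda e)\ge-\frac{n-2}{2\lambda}\qquad\forall\,|e|=1,\ 0<\lambda\le R.\label{der}
\end{equation}
\end{lem}

\pf{Proof} We show that
\begin{equation}
u_{x,\lambda}\le u\qquad\mbox{in } \overline B_1\setminus(B_\lambda(x)\cup\{0\})\label{msi}
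\end{equation}
for $0<\lambda\le R$. Differentiating across $\partial B_\lambda(x)$ then gives (\ref{der}).

For some $r_0>0$, the function $r^{\frac{n-2}2}u(x+re)$ increases on $(0,r_0]$ for every $e$. This gives (\ref{msi}) in $B_{r_0}(x)$ when $\lambda<r_0$. Outside $B_{r_0}(x)$ we have $u_{x,\lambda}\le C\lambda^{n-2}$, while $\inf_{B_1\setminus\{0\}}u>0$ by (\ref{mp}). So (\ref{msi}) holds for small $\lambda$.

Suppose that it holds for all $\lambda\le\bar\lambda$, where $\bar\lambda<R$. By the hypothesis and the strong maximum principle, $u-u_{x,\bar\lambda}>0$ away from $\partial B_{\bar\lambda}(x)$. On that sphere its radial derivative is positive, by the Hopf lemma. Its lower limit at $0$ is positive, by Lemma \ref{touch}. Hence (\ref{msi}) holds for $\lambda$ slightly larger than $\bar\lambda$. \done

\pf{Proof of Theorem \ref{iff}} A solution on $\R^n$ depending only on $x_1$ is not of the form in (iii). Its Kelvin transform is a multiple of $|x|^{2-n}$ on the $x_2$-axis, so it violates (ii). Thus each of (ii) and (iii) implies (i). Now assume (i).

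Suppose that $x_j\to0$ and $|x_j|^{\frac{n-2}2}u(x_j)\to\infty$. Let $z_j$ maximize $(\frac12|x_j|-|x-x_j|)^{\frac{n-2}2}u(x)$ over $\overline B_{|x_j|/2}(x_j)$. Put
$$
2\sigma_j=\tfrac12|x_j|-|z_j-x_j|,\qquad M_j=u(z_j),\qquad r_j=M_j^{-\frac2{n-2}}.
$$
Then $u\le2^{\frac{n-2}2}M_j$ in $B_{\sigma_j}(z_j)$, $|z_j|\ge2\sigma_j$, and $r_j/\sigma_j\to0$. Fix $K>1$. For large $j$, $|x-z_j|\le2Kr_j$ and $\lambda\le Kr_j$, we have on $\partial B_1$
$$
u_{x,\lambda}\le C\lambda^{n-2}M_j\le CK^{n-2}M_j^{-1}<u.
$$
By Lemma \ref{ms}, $|\nabla\log u|\le(n-2)/(2Kr_j)$ in $B_{Kr_j}(z_j)$. Since $K$ is arbitrary, the solutions $v_j(y)=M_j^{-1}u(z_j+r_jy)$ converge to $1$ locally uniformly. For $\epsilon>0$ and large $j$, $v_j+\epsilon|y|^2$ has an interior minimum in $B_1$, and there $A^{v_j}\le C\epsilon I$. For small $\epsilon$ this contradicts $F(cI)=1$. So (ii) holds.

Next let $0<\lambda<|x|\le\epsilon$ and $|y|=1$. The reflection of $y$ in $\partial B_\lambda(x)$ lies in $B_{|x|/2}(x)$. By (ii), $u_{x,\lambda}(y)\le C|x|^{\frac{n-2}2}<u(y)$ if $\epsilon$ is small. Thus (\ref{der}) holds whenever $0<\lambda<|x|\le\epsilon$. Given $0<|y|\le\epsilon/2$, use it with $x=y-\lambda e$. Taking $\lambda=|y|/3$ and arbitrary $e$ gives the first estimate in (\ref{grad}). Taking $\lambda=\epsilon/2$ and $e\perp y$ gives the second.

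Finally let $u$ be a solution in $\R^n$. Applying (\ref{mp}) to its Kelvin transform gives $\liminf_{y\to\infty}|y|^{n-2}u(y)>0$. So for each $x$ we have $u_{x,\lambda}\le u$ outside $B_\lambda(x)$ for all $\lambda$ in a maximal interval $(0,\bar\lambda(x))$. If $\bar\lambda(x)<\infty$, then $u_{x,\bar\lambda(x)}\equiv u$. Otherwise the argument of Lemma \ref{ms}, with Lemma \ref{touch} used at infinity, would enlarge the interval.

If $\bar\lambda(x)=\infty$ for one $x$, then $|y|^{n-2}u(y)\to\infty$, and hence $\bar\lambda\equiv\infty$. Then (\ref{der}) holds for all $x$ and $\lambda$, so $u$ is constant, which is impossible. Therefore $u\equiv u_{x,\bar\lambda(x)}$ for every $x$. By \cite[Lemma 11.1]{LZ}, a positive $C^1$ function with this property has the form in (iii). \done

\section{Proof of Theorem \ref{main}}

By Theorem \ref{iff} there is $T$ such that
\begin{equation}
w\ge-C,\qquad|\nabla w|\le C,\qquad0\le\ow-\uw\le Ce^{-t}\qquad\mbox{for } t\ge T.\label{basic}
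\end{equation}
We must find a solution $W$ of (\ref{ode}) on $\R$ with $w-W=O(e^{-t})$.

By (\ref{h4}), $\Phi$ is $C^1$ in a neighborhood of $\{q\ge c\}$. Solutions of (\ref{ode}) satisfy $q'=h'\chi(q)$, so the sets $\{q=c\}$ and $\{q>c\}$ are invariant. On these sets
$$
|h'|<1,\qquad h\ge s_c:=\tfrac12\log(2c).
$$
Hence every solution with $q\ge c$ extends to $\R$. Those with $q=c$ are $s_c+\log\cosh(t-t_0)$.

We treat three cases: $w$ is unbounded but does not tend to infinity; $w$ is bounded; $w$ tends to infinity. The first two need the following result.

\medskip
\noindent{\bf Theorem A} (\cite{S}, \cite{Fan}). {\it Let ${\cal F}\in C^1(\Sy\times\R^n\times\R\times\overline B_1)$ satisfy $(\partial{\cal F}/\partial M_{ij})>0$ and ${\cal F}(0,0,0,x)\equiv0$. There are $\delta,C>0$ such that every $C^2$ solution of ${\cal F}(\nabla^2\psi,\nabla\psi,\psi,x)=0$ in $B_1$ with $|\psi|\le\delta$ satisfies $\|\psi\|_{C^{2,1/2}(B_{1/2})}\le C$.}
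\medskip

For ${\cal F}\in C^2$ this is Savin's theorem \cite{S}, which suffices if $F\in C^2$. For ${\cal F}\in C^1$ it is the main theorem of Fan \cite{Fan}; see also \cite{LiZ}. In \cite{Fan} the H\"older seminorm of ${\cal F}$ in $x$ is assumed to be small. This is arranged by passing to $r^{-2}\psi(x_0+rx)$ with $r$ small and fixed.

\begin{lem}\label{lim}
Let $t_j\to\infty$, with $\ow(t_j)$ bounded. Then a subsequence of $w(t_j+\cdot,\cdot)$ is locally bounded in $C^{2,1/2}$ and converges in $C^2_{loc}$ to a solution $W(t)$ of (\ref{ode}) on $\R$ with $q\ge c$.
\end{lem}

\pf{Proof} By (\ref{basic}), a subsequence converges locally uniformly to a Lipschitz function $W(t)$. By (\ref{h4}), $\Phi$ is bounded below on bounded sets. So $W$ is locally semiconvex, by Lemma \ref{subsup}. As a limit of solutions, $W$ is a viscosity solution: if $h\in C^2$ touches $W$ from above (below) at a point, then $h''\ge\Phi(h,h')$ ($h''\le\Phi(h,h')$) there. In particular $W''=\Phi(W,W')$ a.e.

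Lemma \ref{blow}, applied to $W(t)$ and $W(-t)$, gives $q\ge c$ a.e.\ on $\{W'\ne0\}$. At almost every point of $\{W'=0\}$ we have $W''=0$, so $\phi(q)=-q<0$ and $q>c$. Consequently $q(W(t),p)\ge c$ for every $t$ and every $p$ between the one-sided derivatives of $W$ at $t$. Since $\Phi$ is locally bounded on $\{q\ge c\}$, the functions touching $W$ from below satisfy $h''\le C$ locally. Hence $W$ is also locally semiconcave. So $W\in C^{1,1}_{loc}$, it solves (\ref{ode}), and $W\in C^3$.

Now apply Theorem A, in local charts, to $\psi=w(t_j+\cdot,\cdot)-W$ and the operator $F(A[W+\psi])-1$. \done

The next lemma takes the place of the Pohozaev identity.

\begin{lem}\label{refl}
Let $T<a<b$, and suppose that for every $\theta$
\begin{enumerate}
\item[(a)] $w(t,\theta)>w(a,\theta)$ for $a<t\le b$,
\item[(b)] $w(t,\theta)<w(b,\theta)$ for $T\le t\le a$,
\item[(c)] $w(T,\theta)<w(a,\theta)$.
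\end{enumerate}
Then $w(t,\theta)<w(a,\theta)$ for all $T\le t<a$ and all $\theta$.
\end{lem}

\pf{Proof} For $\frac{T+a}2\le\lambda\le\frac{a+b}2$ put
$$
I_\lambda=\big[\max\{T,2\lambda-b\},\ \min\{\lambda,a\}\big],\qquad z_\lambda(t,\theta)=w(2\lambda-t,\theta)-w(t,\theta).
$$
Reflection in $\{t=\lambda\}$ is an isometry of the cylinder, so $z_\lambda$ is a difference of two solutions.

At the left endpoint of $I_\lambda$ we have $z_\lambda>0$. If this endpoint is $2\lambda-b$, that is (b). If it is $T$, then $2\lambda-T\in[a,b]$, and we use (a) and (c). At the right endpoint, $z_\lambda>0$ by (a) if $\lambda>a$, and $z_\lambda=0$ if $\lambda\le a$.

Let $m(\lambda)$ be the minimum of $z_\lambda/(\lambda-t)$ over $I_\lambda\times\mathbb S^{n-1}$, where the quotient means $2w_t(\lambda,\theta)$ at $t=\lambda$. The function $m$ is continuous, and $m(\frac{a+b}2)>0$. Suppose that $m(\lambda)=0$ for some $\lambda<\frac{a+b}2$. Then $z_\lambda\ge0$, so $z_\lambda>0$ in the interior by the strong maximum principle. If $\lambda\le a$, the Hopf lemma also gives $w_t(\lambda,\cdot)>0$. Thus $m(\lambda)>0$, a contradiction.

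So $m>0$ throughout. Given $T\le t<a$, take $\lambda=\frac{t+a}2$. \done

\begin{lem}\label{tower}
Either $w$ is bounded on $\{t\ge T\}$, or $\uw(t)\to\infty$.
\end{lem}

\pf{Proof} Otherwise $\liminf\ow<\infty=\limsup\uw$. Fix $\ell>\max\{\liminf\ow,\ow(T)\}$, and fix $t_*>T$ with $\uw(t_*)>\ell$. Let $k(t)=\ow(t)+e^{-t/4}$. Choose $b_j\to\infty$ such that $k(b_j)=\max_{[T,b_j]}k\to\infty$. Let $a_j$ be the last time before $b_j$ at which $k=\ell$. Then $a_j\to\infty$, $b_j-a_j\to\infty$, and $w(a_j,\cdot)\to\ell$ uniformly. We check the hypotheses of Lemma \ref{refl} for $a=a_j$, $b=b_j$ and large $j$.

Condition (c) is clear. For $T\le t\le a$, (\ref{basic}) and $k(b)\ge k(t)$ give
$$
\uw(b)\ge\ow(t)+e^{-a/4}-e^{-b/4}-Ce^{-b}>\ow(t),
$$
which is (b).

Put $\epsilon=e^{-a}$. For $a+\sqrt\epsilon\le t\le b$ we have $k(t)>k(a)$, so
$$
w(t,\theta)-w(a,\theta)\ge\epsilon^{1/4}\big(1-e^{-\sqrt\epsilon/4}\big)-C\epsilon\ge\tfrac18\epsilon^{3/4}.
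$$
Thus, for each $\theta$, $w_t\ge\frac18\epsilon^{1/4}$ somewhere in $(a,a+\sqrt\epsilon)$. By Lemma \ref{lim}, along a subsequence, $|w_{tt}|\le C$ on $[a,a+1]\times\mathbb S^{n-1}$ with $C$ independent of $j$. Hence $w_t\ge\frac18\epsilon^{1/4}-C\epsilon^{1/2}>0$ on $[a,a+\sqrt\epsilon]$. This proves (a).

Lemma \ref{refl} now gives $w(t_*,\theta)<w(a_j,\theta)\to\ell$, contrary to the choice of $t_*$. \done

We turn to bounded $w$. Let ${\cal T}_t$ be the flow of $(s,p)'=(p,\Phi(s,p))$ on $\{q>c\}$. Direct computation gives
\begin{equation}
\Phi_p=-p(1+\phi'),\qquad\Phi_s=-2\Phi+(1-p^2)(1+\phi').\label{dPhi}
\end{equation}
Therefore, along a solution $W$ with $q>c$,
\begin{equation}
\Phi_p=\frac d{dt}\big(\log\chi(q)-2W\big).\label{wr}
\end{equation}

\begin{lem}\label{growth}
Let $K\subset\{q>c\}$ be compact and invariant. There is $S>0$ such that $\|D{\cal T}_{-S}\|\le\frac14e^S$ on $K$.
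\end{lem}

\pf{Proof} Let $z\in K$, and let $W$ be the solution with data $z$. It is even about each zero of $W'$. So either it is nonconstant and periodic, or it is monotone near $-\infty$ and $(W,W')$ tends to an equilibrium as $t\to-\infty$. The linearized equation is $\psi''=\Phi_p\psi'+\Phi_s\psi$.

In the first case $W'$ is a periodic solution of this equation, and by (\ref{wr}) both Floquet multipliers equal $1$. In the second case, by (\ref{dPhi}), the coefficients tend to $\Phi_p=0$ and $\Phi_s=1+\phi'<1$. In both cases solutions grow, as $t\to-\infty$, at an exponential rate less than $1$. So $\|D{\cal T}_{-S}(z)\|<e^S$ for some $S=S(z)>0$.

By compactness there are $\kappa\in(0,1)$ and finitely many $S_i>0$ such that each $z\in K$ satisfies $\|D{\cal T}_{-S_i}(z)\|\le e^{\kappa S_i}$ for some $i$. The chain rule gives $\|D{\cal T}_{-S}\|\le Ce^{\kappa S}$ on $K$ for all $S>0$. Take $S$ large. \done

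\begin{lem}\label{bdd}
If $w$ is bounded on $\{t\ge T\}$, then $w-W=O(e^{-t})$ for a solution $W$ of (\ref{ode}) with $q>c$.
\end{lem}

\pf{Proof} Let $z=(\ow,\ow')$ and $\underline z=(\uw,\uw')$, and let $K$ be the set of limit points of $z(t)$ as $t\to\infty$. Each of $\ow'(t)$ and $\uw'(t)$ equals $w_t(t,\theta)$ for some $\theta$. So, by Lemma \ref{lim}, $z-\underline z\to0$, and $K$ is a compact invariant subset of $\{q\ge c\}$. Solutions with $q=c$ are unbounded, so $K\subset\{q>c\}$.

By Lemma \ref{subsup}, for large $t$,
$$
\ow''=\Phi(z)+\nu_1,\qquad\uw''=\Phi(\underline z)-\nu_2
$$
with nonnegative measures $\nu_1,\nu_2$. Hence $d=\ow-\uw$ satisfies
\begin{equation}
d''=\alpha_1d'+\alpha_0d+\nu_1+\nu_2\label{d}
\end{equation}
with bounded functions $\alpha_0,\alpha_1$. Fix $t$ and let $\rho(s)=\exp(-\int_t^s\alpha_1)$. By (\ref{basic}), $(\rho d')'\ge-Ce^{-t}$ on $[t-1,t+1]$. Therefore
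$$
\rho d'\ge d'(t)-Ce^{-t}\ \mbox{ on } [t,t+1],\qquad\rho d'\le d'(t)+Ce^{-t}\ \mbox{ on } [t-1,t].
$$
Dividing by $\rho$, integrating, and using (\ref{basic}), we get $|d'(t)|\le Ce^{-t}$. Integrating (\ref{d}) then gives $\nu_1((t,t+1])\le Ce^{-t}$. With $S$ from Lemma \ref{growth}, Gronwall's inequality yields, for large $t$,
\begin{equation}
|{\cal T}_{-\sigma}z(t+\sigma)-z(t)|\le C_1e^{-t},\qquad0\le\sigma\le S.\label{pseudo}
\end{equation}

We finish with a standard shadowing argument. For some $\delta>0$, the map ${\cal T}_{-S}$ has Lipschitz constant at most $\frac12e^S$ on each ball of radius $\delta$ centered in $K$. Fix $j_0$ large. For $j_0\le j\le m$ put $\zeta_j={\cal T}_{-(m-j)S}z(mS)$. We claim that
\begin{equation}
|\zeta_j-z(jS)|\le2C_1e^{-jS}.\label{shadow}
\end{equation}
This is trivial for $j=m$. If it holds for $j+1$, then $\zeta_{j+1}$ and $z((j+1)S)$ lie in one of these balls, and by (\ref{pseudo})
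$$
|\zeta_j-z(jS)|\le\tfrac12e^S\cdot2C_1e^{-(j+1)S}+C_1e^{-jS}=2C_1e^{-jS}.
$$
Let $m\to\infty$ along a subsequence for which $\zeta_{j_0}$ converges. We obtain an orbit in $\{q>c\}$ satisfying (\ref{shadow}) for all $j\ge j_0$. Together with (\ref{pseudo}) and (\ref{basic}), this proves the lemma. \done

In the last case no second derivative estimate is available, and we use a first integral of (\ref{ode}). Let $\Psi$ be a primitive of $1/\chi$ on $(c,\infty)$. It is increasing, and $\Psi(c+)=-\infty$. For $s>s_c$ define
$$
H(s,p)=\begin{cases}s-\Psi(q(s,p))&\mbox{if } q(s,p)>c,\\ +\infty&\mbox{otherwise,}\end{cases}\qquad\qquad G(s)=H(s,0).
$$
On the interval $0\le p\le(1-2ce^{-2s})^{1/2}$, the function $H(s,\cdot)$ increases strictly and continuously from $G(s)$ to $\infty$. For $G(s)\le E\le\infty$, let $P_E(s)$ be the point of this interval at which $H=E$. Then
$$
P_E(s)^2=1-2e^{-2s}Q_E(s),
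$$
where $Q_E(s)=\Psi^{-1}(s-E)$ for finite $E$, and $Q_\infty\equiv c$. Since $Q_E'=\chi(Q_E)$, the function $P_E^2$ is $C^2$, and every solution of $W'=P_E(W)>0$ solves (\ref{ode}) with $q\ge c$.

\begin{lem}\label{inf}
If $\uw(t)\to\infty$, there is a solution $W$ of (\ref{ode}) with $q\ge c$ such that $\uw\le W\le\ow$ for all large $t$.
\end{lem}

\pf{Proof} Increase $T$ so that $\uw>s_c$ on $[T,\infty)$. Write $\overline H=H(\ow,\ow')$ and $\underline H=H(\uw,\uw')$. We use two facts.

\begin{enumerate}
\item[(A)] $\overline H$ is nondecreasing on every interval where $\ow'>0$, and $\underline H$ is nonincreasing on every interval where $\uw'>0$.
\item[(B)] Let $h=\ow$ or $\uw$, and $t_0\ge T$. For a.e.\ $s>h(t_0)$ there is $t>t_0$ with $h(t)=s$ and $h'(t)>0$.
\end{enumerate}
Fact (A) follows from (\ref{qin}) and its reverse. These also show that, on such an interval, $q\le c$ persists for $\ow$ and $q>c$ persists for $\uw$. For (B), take the first time after $t_0$ at which $h=s$. A Lipschitz function maps the set where its derivative vanishes or does not exist to a null set.

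Let $\ell_0=\ow(T)$, and choose $T_1>T$ with $\uw>\ell_0$ on $[T_1,\infty)$. Call $t_1\ge T_1$ a {\it floor point} if $\uw\ge\uw(t_1)$ on $[t_1,\infty)$. At a floor point $\uw'\ge0$. In Steps 1 and 2, $t_1$ is a floor point with $E_1:=\underline H(t_1)<\infty$, and $\ell_1=\uw(t_1)$.

\medskip
\noindent{\it Step 1. We have $G\le E_1$ on $[\ell_1,\infty)$, and $\underline H(t)\le E_1$ whenever $t>t_1$ and $\uw'(t)>0$.}

Put $G_1(s)=\max\{E_1,\max_{[\ell_1,s]}G\}$. Let $t>t_1$ with $\uw'(t)>0$, and let $(t',t]$ be the largest interval in $(t_1,t]$ on which $\uw'>0$. Since $\uw'$ has no upward jumps, $t'<t$, and either $t'=t_1$ or $\uw'(t')=0$. By (A),
$$
G(\uw(t))<\underline H(t)\le\underline H(t')\le G_1(\uw(t)).
$$
By (B), $G<G_1$ a.e. But $G_1$ is locally Lipschitz, and it is constant near each point where $G<G_1$. So $G_1\equiv E_1$.

\medskip
\noindent{\it Step 2. We have $G\le E_1$ on $[\ell_0,\infty)$, and $\overline H(t)\le E_1$ whenever $t\ge T$, $\ow(t)\ge\ell_0$ and $\ow'(t)>0$.}

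Put $G_2(s)=\max\{E_1,\sup_{[s,\infty)}G\}$. By Step 1, $G_2=E_1$ on $[\ell_1,\infty)$. Suppose that $\overline H(t')>G_2(\ow(t'))$ at some time $t'$ of the kind just described. Since $\ow'$ has no downward jumps, (A) shows that $\ow'$ can never return to zero. So $\overline H\ge\overline H(t')$ from then on.

Choose $E'$ with $E_1<E'<\overline H(t')$, and let $\tau(s)=\int_{\ell_1}^s P_{E'}^{-1}$. For large $t$, the function $\tau(\ow)-t$ is strictly increasing. By Step 1, the smaller function $\tau(\uw)-t$ is nonincreasing. Hence there are $a_1<a_2$ such that, for large $t$,
$$
\uw(t)\le\tau^{-1}(t+a_1)<\tau^{-1}(t+a_2)\le\ow(t).
$$
By (\ref{basic}), $\tau^{-1}(t+a_2)-\tau^{-1}(t+a_1)\le Ce^{-t}$. Summing along an arithmetic progression shows that $\tau^{-1}$ is bounded, which is false.

Thus $G(\ow)<\overline H\le G_2(\ow)$ at all such times. By (B), $G<G_2$ a.e.\ on $(\ell_0,\infty)$. As in Step 1, $G_2$ is constant, so $G_2\equiv E_1$.

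\medskip
\noindent{\it Step 3.} Let $E\le\infty$ be the infimum of $\underline H$ over all floor points. Then $G\le E$ on $[\ell_0,\infty)$, and
\begin{equation}
\ow'\le P_E(\ow)\qquad\mbox{whenever } t\ge T,\ \ow\ge\ell_0.\label{up}
\end{equation}
This follows from Step 2 if $E<\infty$, and from Lemma \ref{blow} if $E=\infty$.

Suppose that $P_E(s_0)=0$ for some $s_0>\ell_0$. Since $P_E^2$ is nonnegative and $C^2$, we have $P_E(s)\le C|s-s_0|$ near $s_0$. Then (\ref{up}) prevents $\ow$ from reaching $s_0$, which is absurd. So $P_E>0$ on $(\ell_0,\infty)$.

By the definition of $E$, $\uw'\ge P_E(\uw)>0$ at every floor point. If some $t\ge T_1$ were not a floor point, the minimum of $\uw$ on $[t,\infty)$ would be attained at an interior floor point. There $\uw'=0$ by semiconcavity, a contradiction. Hence $\uw'\ge P_E(\uw)$ on all of $[T_1,\infty)$.

Let $\tau$ be a primitive of $1/P_E$ on $(\ell_0,\infty)$. On $[T_1,\infty)$, the function $\tau(\uw)-t$ is nondecreasing, the function $\tau(\ow)-t$ is nonincreasing, and the first does not exceed the second. So some constant $a$ lies between them. The function $W(t)=\tau^{-1}(t+a)$ has the required properties. \done

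\pf{Proof of Theorem \ref{main}} By Lemmas \ref{tower}, \ref{bdd} and \ref{inf} and by (\ref{basic}), $w-W=O(e^{-t})$ for a solution $W$ of (\ref{ode}) with $q\ge c$. This solution extends to $\R$. Put $u^*(x)=|x|^{-\frac{n-2}2}e^{-\frac{n-2}2W(-\log|x|)}$. \done

\section{Proof of Corollary \ref{cor} and Theorem \ref{ref}}

\pf{Proof of Corollary \ref{cor}} If $q\equiv c$ along $W$, then $W=s_c+\log\cosh(t-t_0)$. In this case $u=a+O(|x|)$, and (\ref{sharp}) is clear. Otherwise $H(W,W')$ is a finite constant $E$, and $G(W)\le E$. Since $G(s)\to\infty$ as $s\downarrow s_c$, we get $\inf W>s_c$. This gives (\ref{sharp}).

With $q=\frac12e^{2s}$ we have
\begin{equation}
G'(s)=1-\frac{2q}{\chi(q)}=-\frac{q+\phi(q)}{\chi(q)}.\label{Gp}
\end{equation}
Let $F$ now denote the original homogeneous operator. Then $q+\phi(q)=0$ exactly when $q=1/F(D)$. Also $F(\diag(-\nu,1,\dots,1))>0$ for some $\nu>1$, so $\phi(q)\le-\nu q$ for large $q$. Thus $G$ has exactly one critical point and tends to $\infty$ at both ends of $(s_c,\infty)$. Each finite level set of $H$ is therefore a point or a closed curve without equilibria, and $W$ is periodic. As $E\to\infty$, the minimum of the periodic solution with $H=E$ tends to $s_c$. So the constant in (\ref{sharp}) is optimal. \done

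\pf{Proof of Theorem \ref{ref}} The argument is a linear analysis of the kind in \cite{KMPS} and \cite{HLT}. Here $w$ is bounded. Let $W$ be as in Lemma \ref{bdd}, and put $\psi=w-W$. For large $t$, $(W,W')$ stays in a compact subset of $\{q>c\}$.

By Lemma \ref{lim}, $\psi$ satisfies a uniformly elliptic linear equation with uniformly H\"older coefficients. The Schauder estimates give $|\psi|+|\nabla\psi|+|\nabla^2\psi|\le Ce^{-t}$. Expanding $F(A[W+\psi])=1$, we get
$$
L_0\psi+a(t)\Delta_\theta\psi=O(e^{-(1+\alpha)t}),
$$
where
$$
L_0=\partial_t^2-\Phi_p\partial_t-\Phi_s,\qquad a=-\frac{\phi'(q)}{n-1}\ge a_0>0,
$$
and all coefficients are evaluated along $W$.

Let $\psi_0$ be the spherical mean of $\psi$. By the proof of Lemma \ref{bdd}, the propagator of $L_0$ from time $s$ back to a large time $t\le s$ has norm at most $Ce^{\kappa(s-t)}$, for some $\kappa<1$. Since $(\psi_0,\psi_0')=O(e^{-t})$, variation of constants from $s=\infty$ gives $\psi_0=O(e^{-(1+\alpha)t})$.

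Put $J=e^{-t}(1+W')$, which is comparable to $e^{-t}$. From $L_0W'=0$ and (\ref{dPhi}) we find $L_0J=(n-1)aJ$. So $\eta=\psi/J$ is bounded in $C^2$ and satisfies
$$
\eta_{tt}+\beta\eta_t+a\big(\Delta_\theta\eta+(n-1)\eta\big)=O(e^{-\alpha t}),\qquad\beta=\frac{2J'}J-\Phi_p.
$$
By (\ref{wr}), $\rho=\exp\int\beta$ is comparable to $e^{-2t}$.

The component $b(t)\cdot\theta$ of $\eta$ along the spherical harmonics of degree one satisfies $(\rho b')'=O(e^{-(2+\alpha)t})$ and $\rho b'\to0$. Hence $b'=O(e^{-\alpha t})$, and $b(t)=b_\infty+O(e^{-\alpha t})$.

Let $\eta_\perp$ be the component along the harmonics of degree at least two, and let $m(t)=\int\eta_\perp^2\,d\theta$. On these harmonics $-\Delta_\theta\ge2n$, so
$$
m''+\beta m'-2(n+1)a_0m\ge-Ce^{-\alpha t}.
$$
Choose $0<\delta\le\alpha$ with $\delta^2+\delta\sup|\beta|<2(n+1)a_0$. Comparing the bounded function $m$ with $C'e^{-\delta t}+\epsilon e^{\delta t}$ and letting $\epsilon\to0$, we get $m\le C'e^{-\delta t}$. Since $\eta_\perp$ is uniformly Lipschitz, it also decays exponentially in the maximum norm.

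Altogether $\psi=J\,b_\infty\cdot\theta+O(e^{-(1+\gamma)t})$ for some $\gamma\in(0,1)$. The theorem follows with $b=-b_\infty$, because
$$
u=u^*e^{-\frac{n-2}2\psi},\qquad\frac{n-2}2(1+W')u^*=(n-2)u^*+x\cdot\nabla u^*.
$$
\done

\section{Sharpness of Theorem \ref{main}}

We first make (\ref{h5}) explicit.

\begin{lem}\label{crit}
Assume (\ref{h1})--(\ref{h3}). Condition (\ref{h5}) fails if and only if $\phi$ is finite on $(-\infty,0]$, the solution of (\ref{Q}) exists on $[0,\infty)$, and (\ref{KO}) holds. In that case some solution in $B_2\setminus\{0\}$ is not asymptotic to any radial function.
\end{lem}

\pf{Proof} The ``if'' part was shown in the proof of Lemma \ref{blow}. Conversely, let $e^{-\frac{n-2}2\omega(x_1)}$ be a solution on $\R^n$. Then $\xi=e^\omega$ satisfies
$$
\xi\xi''=\tfrac12\xi'^2+\phi\big(-\tfrac12\xi'^2\big)\ge c.
$$
So $\xi$ is convex and is unbounded on every half line. Hence it has a minimum and tends to infinity at both ends. After a translation and a dilation, $\omega(0)=\omega'(0)=0$. Then $q=Q(\omega)\to-\infty$, and (\ref{oneD}) gives (\ref{KO}).

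This solution is constant on the $x_2$-axis and tends to zero along the $x_1$-axis. So its Kelvin transform is not asymptotic to a radial function. \done

If $U$ is a cone satisfying (\ref{cll}), then $\phi(q)\ge\nu|q|$ for $q<0$, with some $\nu>1$. So either $Q$ does not exist on $[0,\infty)$, or $|Q(s)|\ge\delta e^{(1+\nu)s}$ for $s\ge1$ and some $\delta>0$. In both cases (\ref{h5}) holds.

Condition (\ref{h5}) cannot be read off from the asymptotic cone of $V$. Let $U=\Sy$ and $F(M)=\sum_if(\lambda_i(M))$, where $f$ is smooth, $f'>0$, $f(s)=s$ for $s\ge0$, and
$$
(n-1)f(s)=s\Big(1+\frac\beta{\log|s|}\Big)\qquad\mbox{near }-\infty,
$$
with $\beta\ge0$. The asymptotic cone of $V$ does not depend on $\beta$. Near $-\infty$ we have $\phi(q)=1+|q|(1+\beta/\log|q|)$, so $\log|Q(s)|=2s+\frac\beta2\log s+O(1)$. The integrand in (\ref{KO}) is comparable to $s^{-\beta/4}$. Thus (\ref{h5}) holds exactly when $\beta>4$.

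\begin{lem}
Under the hypotheses of Theorem \ref{main}, for every radial solution $u^*$ in $\R^n\setminus\{0\}$ there is a solution $u$ in $B_2\setminus\{0\}$ which satisfies (\ref{asym}) but is not of the form $(1+o(|x|))$ times a radial function.
\end{lem}

\pf{Proof} Let $v=v(|y|)$ be the Kelvin transform of $u^*$. Let $u$ be the Kelvin transform of $v(|\cdot+b|)$, where $0<|b|<\frac12$. By (\ref{grad}) for $u^*$, $u$ satisfies (\ref{asym}). The oscillation of $\log u$ on $\{|x|=1/\rho\}$ is at least $|\log v(\rho+|b|)-\log v(\rho-|b|)|$. If this were $o(1/\rho)$, summation would give $\log v(\rho)=o(\log\rho)$. But $v(\rho)\le C\rho^{-\frac{n-2}2}$ by Theorem \ref{iff}. \done

\begin{lem}
There is a pair $(F,U)$ satisfying (\ref{h1})--(\ref{h3}) and (\ref{h5}) for which the conclusion of Theorem \ref{main} is false.
\end{lem}

\pf{Proof} Let $c=1/n<q_0<2q_0<q_1$. Choose a smooth bijection $\phi_0:[c,q_1)\to(-\infty,c]$ with $\phi_0'<0$ and $\phi_0'(c)=1-n$, such that $\phi_0(q)=-\frac12(q+q_0)$ on $[q_0,2q_0]$. Put
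$$
f(s)=1-(n-1)\phi_0^{-1}(s)\ \mbox{ for } s\le c,\qquad f(s)=s\ \mbox{ for } c\le s\le q_1.
$$
Extend $f$ to a $C^1$ function on $\R$ with $f'>0$ and $\sup f<q_1+(n-2)(nq_1-1)$. Let $F(M)=\sum_if(\lambda_i(M))$ on $U=\Sy$. Then $\phi=\phi_0$ on $[c,q_1)$. Moreover $\sup f+(n-1)\inf f<1$, so $\phi=\infty$ near $-\infty$, and (\ref{h5}) holds by Lemma \ref{crit}.

Define $H$ and $G$ as before, for $c<q<q_1$, and let $s_0=\frac12\log(2q_0)$. By (\ref{Gp}), $G'<0$ when $q_0<q\le2q_0$, and $G'<1$ everywhere. So if $q_1$ is close to $2q_0$, then $G<G(s_0)$ on $(s_0,\frac12\log(2q_1)]$.

By (\ref{dPhi}), $(s_0,0)$ is a saddle with exponents $\pm1/\sqrt2$. Let $W$ be a solution of (\ref{ode}) which decreases to $s_0$ as $t\to\infty$. After a translation in $t$, it defines a solution in $B_2\setminus\{0\}$. Followed backward, it keeps $H=G(s_0)$, so $W'$ does not vanish. It therefore reaches $q=q_1$ in finite time, where $W''\to-\infty$. Thus it does not extend to a $C^2$ solution on $\R$. Since $W-s_0$ is asymptotic to a positive multiple of $e^{-t/\sqrt2}$, no other solution of (\ref{ode}) is within $O(e^{-t})$ of $W$. \done

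\end{document}
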